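\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\rd}{\mathbb{R}^3}
\newcommand{\T}{\mathbb{T}^3}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Step}[1]{\smallskip\emph{Step} #1.}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
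\newtheorem{defin}[theo]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[From the Kac particle system to Leray's solutions]{Convergence of the Kac particle system to Leray's solutions of the Navier--Stokes--Fourier equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spatially inhomogeneous Kac particle system with hard-sphere collisions converges, in a single limit, to Leray's weak solutions of the three-dimensional incompressible Navier--Stokes--Fourier system. The result holds for arbitrary times and arbitrary data of finite energy, with no cutoff on the velocities, as soon as the number of particles exceeds a fixed power of the inverse Knudsen number. Collisions are localized at the scale of the mean free path by a kernel with an algebraic tail. The transport coefficients are explicit, and the energy inequality holds almost surely.
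\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The Boltzmann equation}
On the diffusive time scale, a gas of hard spheres in the torus $\T=\rd/\mathbb Z^3$ with Knudsen number $\e$ is described by
\begin{equation}\label{be}
\e\partial_tf+v\cdot\nabla_xf=\frac1\e\int_{\rd}\int_{\mathbb S^2}|v-v_*|\big[f(v')f(v'_*)-f(v)f(v_*)\big]d\sigma dv_*.
\end{equation}
Here $d\sigma$ is the uniform probability measure and
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
Let $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. For solutions $f=M(1+\e g)$, the fluctuation $g$ approaches $u\cdot v+\theta(|v|^2-5)/2$ as $\e\to0$, where
\begin{equation}\label{nsf}
\partial_tu+u\cdot\nabla u+\nabla P=\nu\Delta u,\qquad \dv u=0,\qquad \partial_t\theta+u\cdot\nabla\theta=\kappa\Delta\theta .
\end{equation}
Kac \cite{Kac} introduced his particle system to justify the kinetic description of a gas. In the spirit of Hilbert's sixth problem, we ask whether it also yields the fluid equations \eqref{nsf}, globally in time and with an explicit relation between $\e$ and the number of particles.

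\subsection{Assumptions}
Collisions are localized by a radial probability density $\chi\in C^1(\rd)$ such that, for some $p\in(5,6)$ and $0<c_0<c_1$,
\begin{equation}\label{chi}
c_0(1+|\xi|)^{-p}\le\chi(\xi)\le c_1(1+|\xi|)^{-p},\qquad|\nabla\chi|\le c_1\chi .
\end{equation}
We set $m=\frac13\int|\xi|^2\chi(\xi)d\xi$ and denote by $\chi_\e$ the periodization of $\e^{-3}\chi(\cdot/\e)$.

Let $u_0,\theta_0\in L^2(\T)$, with $\dv u_0=0$ and $\int\theta_0=0$. We consider probability densities $f_0^\e$ on $\T\times\rd$ such that
\begin{equation}\label{init}
f_0^\e=M(1+\e g^\e_0),\qquad g_0^\e\to g_{\rm in}:=u_0\cdot v+\theta_0\frac{|v|^2-5}2\quad\text{in }L^2(Mdxdv).
\end{equation}
Such densities always exist: truncate $g_{\rm in}$ at height $\e^{-1/2}$ and subtract the mean.

\subsection{Some notations}
We write $z=(x,v)$, $y=v-v_*$ and $\av\psi=\int\psi Mdv$. For a kernel $k(v,v_*)$ we put $k[a,b]=\iint k\,a(v)b(v_*)M(v)M(v_*)dvdv_*$. We define
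\[
\cA^\pm\psi(v,v_*)=|y|\int_{\mathbb S^2}\big[\psi(v')\pm\psi(v'_*)-\psi(v)\mp\psi(v_*)\big]d\sigma
\]
and $L^\pm\psi(v)=\int\cA^\pm\psi(v,v_*)M(v_*)dv_*$. Thus $L:=L^+$ is the linearized collision operator, whose kernel is $\cN=\operatorname{span}(1,v_1,v_2,v_3,|v|^2)$. Since $v'$ and $v'_*$ have the same law, $\cA^-\psi=|y|(\psi(v_*)-\psi(v))$.

Let $\cO$ be the space of smooth functions of $v$ all of whose derivatives have polynomial growth. We set
\[
\sA=v\otimes v-\tfrac13|v|^2I,\qquad\sB=\tfrac12(|v|^2-5)v,
\]
and let $\hat\sA,\hat\sB\in\cN^\perp$ solve $L\hat\sA=-\sA$ and $L\hat\sB=-\sB$. The Chapman--Enskog coefficients of \eqref{be} are $\nu_0=\frac1{10}\av{\sA:\hat\sA}$ and $\kappa_0=\frac2{15}\av{\sB\cdot\hat\sB}$. Those of the particle system will be
\begin{equation}\label{coef}
\nu=\nu_0+\frac{4m}{3\sqrt\pi},\qquad\kappa=\kappa_0+\frac{4m}{5\sqrt\pi}.
\end{equation}
Finally, $\Pi$ is the projection onto divergence-free fields.

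\subsection{Weak solutions}
We fix an arbitrary $T>0$.

\begin{defin}
A Leray solution of \eqref{nsf} is a pair $(u,\theta)\in L^2(0,T;H^1)$, weakly continuous from $[0,T]$ to $L^2$, which solves \eqref{nsf} in the sense of distributions, starts from $(u_0,\theta_0)$, and satisfies for all $t\le T$
\begin{equation}\label{energy}
\frac12\|u_t\|_2^2+\frac54\|\theta_t\|_2^2+\int_0^t\Big(\nu\|\nabla u_s\|_2^2+\frac52\kappa\|\nabla\theta_s\|_2^2\Big)ds\le\frac12\|u_0\|_2^2+\frac54\|\theta_0\|_2^2 .
\end{equation}
We denote by $\cS(\nu,\kappa)$ the set of these solutions.
\end{defin}

For $\theta_0=0$, this contains the energy inequality of Leray \cite{Leray}. We compare two fields $U,U'$ through their Fourier coefficients in $x$:
\[
d(U,U')=\sum_{k\in\mathbb Z^3}2^{-|k|}\min\Big(1,\int_0^T|\hat U(t,k)-\hat U'(t,k)|dt\Big).
\]

\subsection{The particle system}
The Kac system is the Markov process $\bZ_t=(X^i_t,V^i_t)_{i\le N}$ on $(\T\times\rd)^N$ with generator
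\begin{equation}\label{gen}
\mathcal L\Phi(\bz)=\frac1\e\sum_iv_i\cdot\nabla_{x_i}\Phi+\frac1{\e^2N}\sum_{i<j}r_{ij}\int_{\mathbb S^2}\big[\Phi(\bz^{ij,\sigma})-\Phi(\bz)\big]d\sigma .
\end{equation}
Here $r_{ij}=\chi_\e(x_i-x_j)|v_i-v_j|$, and $\bz^{ij,\sigma}$ is obtained from $\bz$ by replacing $(v_i,v_j)$ with $(v_i',v_j')$. Momentum and kinetic energy are conserved. The jump rates are therefore bounded along each trajectory, and the process is well defined. The initial law is $(f_0^\e)^{\otimes N}$.

We introduce the empirical measure, its fluctuation, and the velocity and temperature fields:
\begin{gather*}
\mu_t=\frac1N\sum_i\delta_{(X^i_t,V^i_t)},\qquad g_t=\frac{\mu_t-Mdxdv}\e,\\
u^\e_t(dx)=\int v\,g_t(dx,dv),\qquad\theta^\e_t(dx)=\int\frac{|v|^2-5}5\,g_t(dx,dv).
\end{gather*}
The integral of a function $\Phi$ against $g_t$ is denoted by $g_t(\Phi)$, and likewise for $\mu_t$.

\subsection{Main result}

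\begin{theo}\label{main}
Assume \eqref{chi} and \eqref{init}, and let $\nu,\kappa$ be given by \eqref{coef}. Let $\e\to0$, with $N=N_\e\ge\e^{-27}$.

(i) We have $d\big((\Pi u^\e,\theta^\e),\cS(\nu,\kappa)\big)\to0$ in probability. The laws of $(\Pi u^\e,\theta^\e)$ are tight, and every limit point is almost surely a Leray solution.

(ii) The incompressibility and Boussinesq relations hold in the limit: the Fourier coefficients of $u^\e-\Pi u^\e$ and of $\int|v|^2g_t(dx,dv)$, integrated against any function of $C^1([0,T])$, tend to $0$ in probability.
\end{theo}

If \eqref{nsf} has a smooth solution on $[0,T]$, classical weak--strong uniqueness shows that it is the only element of $\cS(\nu,\kappa)$. The fields then converge to it in probability.

The terms proportional to $m$ in \eqref{coef} come from the transfer of momentum and energy between partners at distinct positions. They disappear when the range is small compared with the mean free path.

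\begin{cor}\label{cor}
Under the same assumptions, there is a family $\lambda_\e\to0$ such that, if $\chi_\e$ is replaced by $\chi_{\lambda_\e\e}$ in \eqref{gen}, then $d\big((\Pi u^\e,\theta^\e),\cS(\nu_0,\kappa_0)\big)\to0$ in probability.
\end{cor}

\subsection{Known results, approaches and comments}
For the spatially homogeneous equation, Kac's program is far advanced. Mischler and Mouhot \cite{MM} proved uniform in time propagation of chaos for hard spheres and Maxwell molecules. Liu, Xu and Zhang \cite{LXZ}, whose work is our starting point, obtained by coupling the rate $N^{-1/3+}$ in squared Wasserstein distance for hard potentials and hard spheres, on bounded time intervals. Soft potentials are treated in \cite{FM,LXZ2}. With positions, the mollified equation of Povzner \cite{Pov} was derived in \cite{GM}, and the local equation in \cite{Mel,Rez}. These inhomogeneous results concern a fixed Knudsen number, whereas a unit of time in \eqref{nsf} contains $\e^{-2}$ collisions per particle.

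From the Boltzmann equation, Leray's solutions were obtained by Golse and Saint-Raymond \cite{GSR1,GSR2}, who completed the program of Bardos, Golse and Levermore \cite{BGL}; see also \cite{LM2}. One may chain this with the limit $N\to\infty$ and with the localization limit of \cite{EH}. This gives no relation between $N$ and $\e$, because the intermediate solutions are obtained by compactness. Deng, Hani and Ma \cite{DHM} start from Newtonian hard spheres. They reach smooth fluid solutions, with a collision rate that diverges extremely slowly with $N$; see the discussions in \cite{BGSS,PS}.

For stochastic gases in the continuum, smooth solutions of the Euler equations were derived in \cite{LP} and, with a modified kinetic energy, in \cite{OVY}. The closest results to ours concern lattice gases with finitely many velocities. Esposito, Marra and Yau \cite{EMY} derived smooth solutions of the Navier--Stokes equations, and Quastel and Yau \cite{QY} derived global weak solutions. To our knowledge, Theorem \ref{main} is the first derivation of Leray's solutions, with a polynomial scaling, from a gas in continuous space with unbounded velocities and the true kinetic energy.

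Since Leray's solutions are not known to be stable, we use no coupling. We rely on the entropy and its dissipation, as in \cite{GPV}. We borrow the corrected test functions from \cite{BGL,EMY}, the square root of the density and the logarithmic velocity truncation from \cite{GSR2}, and the treatment of acoustic waves from \cite{LM1}. Three arguments replace renormalized solutions and velocity averaging.
\begin{itemize}
\item A hard-sphere collision forgets which partner carried which velocity. The dissipation therefore controls the spatial increments of the local mean of every H\"older observable (Lemma \ref{swap}).
\item The entropy bound allows holes in the gas, of total volume $\e^2$. The tail of $\chi$ bridges these holes (Lemma \ref{poinc}) and slows down the fast particles (Lemma \ref{fast}).
\item The energy inequality follows pathwise from an exponential martingale of the time-reversed process, an idea familiar from fluctuation theory \cite{BDGJL}.
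\end{itemize}

The theorem has limitations. The tail of $\chi$ may have arbitrarily small mass, but it is used in an essential way, and compactly supported kernels are not covered. We treat only hard spheres. We did not optimize the exponent $27$, and the method requires many particles within the interaction range.

\subsection{Plan of the paper}
Section 2 contains the basic estimates. In Section 3 we control the fast particles and the spatial oscillations. Section 4 evaluates the collision currents, and in Section 5 we pass to the limit.

Throughout, $\e$ is small and $R=\log(1/\e)$. The constants $C$ (large) and $c>0$ (small) may depend on $\chi$, $T$, the data and fixed test functions, but not on $\e$ or $N$. We write $a\lesssim b$ for $a\le CR^Cb$. For a function $X$ of the configuration, we set
\[
\bE[X]=\int_0^T\E[X(\bZ_t)]dt .
\]
The notation $X=O(b)$ means $\bE|X|\lesssim b$, and $X=o(1)$ means $\bE|X|\to0$.

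\section{Preliminaries}

\subsection{The linearized operator}

\begin{lem}\label{lin}
(i) The operators $L^\pm$ map $\cO$ into $\cO$, and $L(C_c^\infty)$ is dense in $\cN^\perp\subset L^2(M)$. The components of $\hat\sA$ and $\hat\sB$ belong to $\cO$.

(ii) For $\fg=\rho+u\cdot v+\theta\frac{|v|^2-3}2$, we have
\begin{gather*}
\tfrac12\cA^+\hat\sA[\fg,\fg]=u\otimes u-\tfrac13|u|^2I,\qquad\tfrac12\cA^+\hat\sB[\fg,\fg]=\tfrac52\theta u,\\
\av{\fg v_k\hat\sA_{ij}}=\nu_0\big(u_i\delta_{jk}+u_j\delta_{ik}-\tfrac23u_k\delta_{ij}\big),\qquad\av{\fg v_k\hat\sB_j}=\tfrac52\kappa_0\theta\delta_{jk},\\
-\tfrac m4\av{\fg L^-v}=(\nu-\nu_0)u,\qquad-\tfrac m4\big\langle\fg L^-\tfrac{|v|^2}2\big\rangle=\tfrac52(\kappa-\kappa_0)\theta .
\end{gather*}
\end{lem}

\begin{proof}
(i) Integrating with respect to $y$ instead of $v_*$ shows that $L^\pm\cO\subset\cO$. Classically \cite{CIP}, $L$ is self-adjoint, has a spectral gap, and is a compact perturbation of a multiplication operator. So $C_c^\infty$ is a core, which gives the density.

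We use the following result \cite[Section 4]{GMM}. For $k>2$, the semigroup generated by $f\mapsto ML(f/M)$ decays exponentially in $L^1((1+|v|)^kdv)$ on the functions with zero mass, momentum and energy. By duality,
\begin{equation}\label{inv}
\sup_v\frac{|L^{-1}\varphi|}{(1+|v|)^k}\le C_k\sup_v\frac{|\varphi|}{(1+|v|)^k}\qquad\text{for }\varphi\in\cN^\perp .
\end{equation}
Let $\tau_e$ be the translation by $e$, and let $L_W$ be the operator $L$ with $M(v_*)$ replaced by $W(v_*)$. Translation invariance gives
\[
L(\tau_e\psi-\psi)=\tau_eL\psi-L\psi-L_{\tau_eM-M}\tau_e\psi .
\]
Suppose that $\psi$, $L\psi$ and $\nabla L\psi$ have polynomial growth. For $|e|\le1$, the right side is bounded by $C|e|(1+|v|)^k$ for some $k$. So is the projection of $\tau_e\psi-\psi$ onto $\cN$, as one sees by moving the translation onto the Gaussian factor. By \eqref{inv}, $\nabla\psi$ has polynomial growth, and $L\nabla\psi=\nabla L\psi-L_{\nabla M}\psi$. By induction, $\hat\sA,\hat\sB\in\cO$.

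(ii) We have $\cA^+\psi[e^{s\fg},e^{s\fg}]=0$ for small $s$. The terms of order $s^2$ give $\cA^+\psi[\fg,\fg]=-\av{\fg^2L\psi}$, and the first line follows by computing Gaussian moments. The second line follows from isotropy and from $\hat\sA,\hat\sB\perp\cN$. For the third, note that $L^-$ is symmetric, preserves parity, annihilates constants, and satisfies
\begin{equation}\label{Lminus}
-\av{\psi L^-\psi}=\tfrac12\big(|y|(\psi(v)-\psi(v_*))^2\big)[1,1].
\end{equation}
Under $M\otimes M$, the vectors $v\pm v_*$ are independent with law $N(0,2I)$, and $|y|^3$ has mean $32/\sqrt\pi$. So \eqref{Lminus} equals $16/(3\sqrt\pi)$ for $\psi=v_1$, and $8/\sqrt\pi$ for $\psi=|v|^2/2$.
\end{proof}

\subsection{The entropy dissipation}
The measure $\Gamma=(Mdxdv)^{\otimes N}$ is invariant. Under $\Gamma(d\bz)d\sigma$, the pair $(\bz,\bz^{ij,\sigma})$ is exchangeable, and $r_{ij}$ takes the same value at both points. Let $F_t$ be the density of $\bZ_t$ with respect to $\Gamma$. By \eqref{init} and Jensen's inequality,
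\begin{equation}\label{L2}
\int F_t\log F_t\,d\Gamma\le\log\int F_t^2d\Gamma\le\log\int F_0^2d\Gamma\le C_0N\e^2 .
\end{equation}
We also have $\E[\mu_t(|v|^2)]\le C$, by conservation of energy. For a family $\Xi=(\Xi_{ij}(\bz,\bz'))_{i\ne j}$, we set $\Xi_{ij}^*(\bz,\bz')=\Xi_{ij}(\bz',\bz)$ and
\[
\Av(\Xi)(\bz)=\frac1{N^2}\sum_{i\ne j}\int\Xi_{ij}(\bz,\bz^{ij,\sigma})d\sigma .
\]
The $H$-theorem and the inequality $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$ give
\begin{equation}\label{diss}
\int_0^T\!\!\int\Av\Big(r\big(\sqrt{F_t(\bz)}-\sqrt{F_t(\bz')}\big)^2\Big)d\Gamma dt\le C_0\e^4 .
\end{equation}

\begin{lem}\label{flux}
(i) For every family $\Xi$ growing at most linearly in the velocities,
\[
\big|\bE\Av(\Xi)\big|\le C\e^2\big(\bE\Av(\Xi^2/r)\big)^{1/2}+\bE\Av|\Xi+\Xi^*| .
\]
(ii) Suppose that $\Xi^*=-\Xi$, that $|\Xi_{ij}|\le K(1+|v_i|+|v_j|)$, and that $\Xi_{ij}$ does not depend on the velocities of the other particles. Then
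\[
\bE|\Av(\Xi)|\le C\e^2\big(\bE\Av(\Xi^2/r)\big)^{1/2}+CKN^{-1/2}.
\]
\end{lem}

\begin{proof}
(i) Let $a=\sqrt{F_t(\bz)}$ and $a'=\sqrt{F_t(\bz')}$, and write $\Xi a^2=\Xi a(a-a')+\Xi aa'$. The first term is bounded by the Cauchy--Schwarz inequality and \eqref{diss}. By exchangeability, the second has the same integral as $\frac12(\Xi+\Xi^*)aa'$. We conclude with $2aa'\le a^2+a'^2$.

(ii) Let $Y=\Av(\Xi)$, $\tau=KN^{-1/2}$ and $S=\max(-1,\min(1,Y/\tau))$, so that $|Y|\le\tau+SY$. A collision of $i$ and $j$ changes $Y$ by at most $CKN^{-1}(1+|v_i|+|v_j|+\mu(|v|))$. We apply (i) to $S(\bz)\Xi$. The last term is then at most $CK^2(N\tau)^{-1}\bE[\mu(1+|v|^2)]\le C\tau$.
\end{proof}

\subsection{Coarse graining}
Let $\ell=1/\lceil\e^{-4}\rceil$. We divide $\T$ into cubes of side $\ell$. We divide $\rd$ into the cubes of a grid of side $\ell$ that meet $\{|v|\le2R\}$, and one remaining set. On each product cell, let $G$ be the ratio of its masses under $\mu$ and $Mdxdv$. Then $n(x)=\av{G(x,\cdot)}$ is the normalized number of particles in the cube containing $x$. We define
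\[
\cG=\Big\{\bz:\int\av{G\log G}dx\le(C_0+3)\e^2\Big\}.
\]
There are $\mathsf n\le C\e^{-24}R^3$ cells. By the method of types and the assumption $N\ge\e^{-27}$,
\[
\Gamma(\cG^c)\le(N+1)^{\mathsf n}e^{-(C_0+3)N\e^2}\le e^{-(C_0+2)N\e^2}.
\]
The Cauchy--Schwarz inequality and \eqref{L2} then give
\begin{equation}\label{good}
\Pr(\bZ_t\notin\cG)\le e^{-N\e^2}\qquad\text{for every }t .
\end{equation}
In all the estimates below, the contribution of $\cG^c$ is at most $\e^{-C}\mu(1+|v|)\one_{\cG^c}$, which is $O(\e^k)$ for every $k$. We therefore argue on $\cG$ without further mention.

Let $\hat\chi_\e$ be built from $(1+|\xi|)^2\chi(\xi)$ as $\chi_\e$ is built from $\chi$. It is bounded in $L^1$ because $p>5$. It is at most $C\e^{-3}$, and it varies by a bounded factor over distances of order $\e$. Since $s\log s-s+1\ge(\sqrt s-1)^2$, we have on $\cG$
\begin{equation}\label{hell}
\int(\sqrt n-1)^2dx\le\int\av{(\sqrt G-1)^2}dx\le C\e^2 .
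\end{equation}
Set $\Omega=\{\frac12\le n\le2\}$. Splitting $n$ at height $2$, we deduce
\begin{equation}\label{crowd}
|\Omega^c|+\int_{n>2}n\le C\e^2,\qquad\sup_x\hat\chi_\e*n\le\frac C\e,\qquad\int n\,(\hat\chi_\e*n)\le C .
\end{equation}

We discard the crowded cubes by setting $G^\circ=G\one_{n\le2}$ and $n^\circ=n\one_{n\le2}$. We then define
\[
g^\circ=\frac{G^\circ-1}\e=q+\frac\e4q^2,\qquad\text{where}\quad q=\frac2\e\big(\sqrt{G^\circ}-1\big),
\]
with $g^\circ=q=0$ outside $\cG$. By \eqref{hell}, \eqref{crowd} and $n^\circ\le2$,
\begin{equation}\label{qb}
\int\av{q^2}dx\le C,\qquad\int\av{|g^\circ|}^2dx\le C .
\end{equation}
Let $h=\e^{1/3}R$. An exponent $h$ denotes the average in $x$ over balls of radius $h$. Young's inequality gives
\begin{equation}\label{qh}
\big\|\av{|(g^\circ)^h-q^h|}\big\|_2\le C\e h^{-3/2}\le C\e^{1/2}.
\end{equation}

We fix a smooth $\zeta:\rd\to[0,1]$, equal to $1$ on $\{|v|\le1\}$ and supported in $\{|v|\le2\}$, and we write $\psi^R=\zeta(v/R)\psi$. For $\phi$ smooth and $\psi\in\cO$, we have on $\cG$
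\begin{equation}\label{repl}
\Big|g(\phi\psi^R)-\int\phi\av{q^h\psi}dx\Big|\le C\e^c .
\end{equation}
Indeed, we replace successively $\mu$ by $GM$, $G$ by $G^\circ$, $g^\circ$ by $q$, $\psi^R$ by $\psi$, and $q$ by $q^h$. The respective errors are $\lesssim\ell/\e$, $\e$, $\e$, $\e$ and $h$.

\section{Fast particles and spatial regularity}

We set $\alpha=p-3\in(2,3)$. By \eqref{chi}, for $\e\le s\le1$,
\begin{equation}\label{tail}
\chi_\e(x)\ge c\,(\e/s)^\alpha s^{-3}\qquad\text{if }|x|\le2s .
\end{equation}

\subsection{The fast particles}

\begin{lem}\label{fast}
We have $\bE\big[\mu(|v|\one_{|v|\ge R/2})\big]\le C\e^{3+c}$.
\end{lem}

\begin{proof}
Choose $b>0$ with $\alpha(1+b)<3$, and set
\[
s=\e^{(2-b)/3},\qquad\omega=(\e/s)^\alpha\ge\e^{1-c},\qquad w(x)=s^{-3}\one_{|x|\le s}.
\]
Then $\chi_\e\ge c\,\omega w$ by \eqref{tail}. Let $J=\lceil4/b\rceil$ and $\varrho\in[2^{-J}R,R]$. By \eqref{hell}, the square roots of the masses of a union of cells under $\mu$ and $Mdxdv$ differ by at most $C\e$. Since $\e^2s^{-3}=\e^b$, we get for every $x$
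\begin{equation}\label{bath}
\int w(x-x_*)\one_{|v_*|\le1}\mu(dz_*)\ge c,\qquad\int w(x-x_*)\one_{|v_*|\ge\varrho/2}\,\mu(dz_*)\le C\e^b .
\end{equation}

Let $E_{ij}$ be the indicator of $\{|v_i|\ge\varrho,\ |v_j|\le1,\ |v_i'|\ge\varrho/2,\ |v_j'|\ge\varrho/2\}$. Put $\Xi_{ij}=\omega w(x_i-x_j)|v_i-v_j|E_{ij}$, $a=\bE\Av(\Xi)$ and $a^*=\bE\Av(\Xi^*)$. Lemma \ref{flux}-(i), applied to $\Xi-\Xi^*$, gives $a-a^*\le C\e^2\sqrt{a+a^*}$. Hence $a\le3a^*+C\e^4$.

Let $X(\varrho)=\bE[\mu(|v|\one_{|v|\ge\varrho})]$. If $|v_i|\ge\varrho$ and $|v_j|\le1$, then $E_{ij}=1$ whenever $|\sigma\cdot v_i|\le|v_i|/4$. On the other hand, $E^*_{ij}=1$ forces $|v_i|,|v_j|\ge\varrho/2$. By \eqref{bath}, up to negligible terms,
\[
a\ge c\,\omega X(\varrho),\qquad a^*\le C\omega\e^bX(\varrho/2).
\]
Thus $X(\varrho)\le C\e^{3+c}+C\e^bX(\varrho/2)$. We iterate this $J$ times from $\varrho=R/2$ and use $X\le C$.
\end{proof}

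\subsection{Exchanging velocities}
Let $\varphi$ be supported in $\{|v|\le2R\}$, and let $\|\varphi\|$ be the sum of its supremum norm and its $\frac12$-H\"older seminorm. We set
\[
\Upsilon_\varphi=\frac1\e\Big(\frac{\av{G\varphi}}n-\av\varphi\Big),\qquad U_\varphi=\big\langle g^\circ(\varphi-\av\varphi)\big\rangle=n^\circ\Upsilon_\varphi,
\]
with $\Upsilon_\varphi=0$ where $n=0$. For a function $\Upsilon$ on $\T$, we define
\[
\cD(\Upsilon)=\e^{-2}\iint\chi_\e(x-x_*)n(x)n(x_*)|\Upsilon(x)-\Upsilon(x_*)|^2dxdx_* .
\]

\begin{lem}\label{swap}
We have $\bE[\one_\cG\cD(\Upsilon_\varphi)]\le C\|\varphi\|^2$.
\end{lem}

\begin{proof}
We may assume that $\varphi$ is real and $\|\varphi\|=1$. Let $\bar\varphi(x)$ be the mean of $\varphi(v_i)$ over the particles in the cube of $x$. Let $w(x,x_*)$ be the minimum of $\chi_\e(\cdot-\cdot)$ over the product of the cubes of $x$ and $x_*$, so that $c\chi_\e\le w\le\chi_\e$. We take
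\[
\Xi_{ij}=w(x_i,x_j)\big(\bar\varphi(x_i)-\bar\varphi(x_j)\big)\big[\varphi(v_i)-\varphi(v_j)-\varphi(v'_i)+\varphi(v'_j)\big],
\]
where $\bar\varphi$ is computed before the collision. The last two terms in the bracket cancel after integration in $\sigma$. Therefore
\[
\Av(\Xi)=Y:=\iint w\,n(x)n(x_*)|\bar\varphi(x)-\bar\varphi(x_*)|^2dxdx_* .
\]
Since $|v_i'-v_j'|=|v_i-v_j|$, the square of the bracket is at most $4|v_i-v_j|$. Thus $\Av(\Xi^2/r)\le4Y$.

A collision changes $\bar\varphi(x_i)$ by at most $4$ divided by the population of the cube of $x_i$. The sum over $i$ of the inverse populations is at most $\ell^{-3}$. Hence $\Av|\Xi+\Xi^*|\le C\e^{-3}\ell^{-3}N^{-1}\le C\e^4$.

Lemma \ref{flux}-(i) now gives $\bE Y\le C\e^2(\bE Y)^{1/2}+C\e^4$, that is, $\bE Y\le C\e^4$. Finally, $|\bar\varphi-\av{G\varphi}/n|\le C\ell^{1/2}\le C\e^2$, and we conclude with the last bound in \eqref{crowd}.
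\end{proof}

The next lemma is deterministic. We denote by $\bar\Upsilon(x)$ the mean of $\Upsilon$ over the part of $\Omega$ lying in the ball of center $x$ and radius $h$. By \eqref{crowd}, this part fills at least half of the ball.

\begin{lem}\label{poinc}
On $\cG$, for every bounded $\Upsilon$ and every $|e|\le1$,
\[
\int n|\Upsilon-\bar\Upsilon|^2\le C\e^c\cD(\Upsilon),\qquad\|\bar\Upsilon(\cdot+e)-\bar\Upsilon\|_2^2\le C(|e|^2+\e^c)\cD(\Upsilon).
\]
\end{lem}

\begin{proof}
Write $\cD=\cD(\Upsilon)$. Since $\alpha<3$, \eqref{tail} gives
\begin{equation}\label{osc}
h^{-3}\iint_{|x-x_*|\le2h}n(x)n(x_*)|\Upsilon(x)-\Upsilon(x_*)|^2\le C(h/\e)^\alpha\e^2\cD\le C\e^c\cD .
\end{equation}
This implies the first bound.

For the second, let $e\neq0$, $J=\lceil|e|/\e\rceil$ and
\[
\delta(s)=\int_{\Omega\cap(\Omega-s)}|\Upsilon(x+s)-\Upsilon(x)|^2dx .
\]
We have $\int_{|s|\le2\e}\delta(s)ds\le C\e^5\cD$. So there is $s$ with $|s|\le\e$ and $\delta(s)+\delta(e/J-s)\le C\e^2\cD$. We join $x$ to $x+e$ by $2J$ steps, equal alternately to $s$ and $e/J-s$. Let $\Omega_e$ be the set of those $x$ for which all the points of this chain lie in $\Omega$. By the Cauchy--Schwarz inequality,
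\begin{equation}\label{chain}
\int_{\Omega_e}|\Upsilon(x+e)-\Upsilon(x)|^2dx\le CJ^2\e^2\cD\le C(|e|+\e)^2\cD .
\end{equation}
Moreover, $|\Omega_e^c|\le(2J+1)|\Omega^c|\le C\e$, while $h^3=\e R^3$. Hence $\Omega_e$ fills half of every ball of radius $h$. We average the inequality
\begin{align*}
|\bar\Upsilon(x+e)-\bar\Upsilon(x)|^2\le{}&3|\bar\Upsilon(x+e)-\Upsilon(x'+e)|^2\\
&+3|\Upsilon(x'+e)-\Upsilon(x')|^2+3|\Upsilon(x')-\bar\Upsilon(x)|^2
\end{align*}
over $x'\in\Omega_e$ with $|x'-x|\le h$, and then integrate in $x$. The middle term is bounded by \eqref{chain}, and the other two by \eqref{osc}.
\end{proof}

\begin{prop}\label{reg}
We have $\|U_\varphi\|_2\le C\sup|\varphi|$ and, for $|e|\le1$,
\begin{gather}
\bE\|U_\varphi(\cdot+e)-U_\varphi\|_2^2\le C(|e|^2+\e^c)\|\varphi\|^2,\label{trans}\\
\bE\Big[\one_\cG\int_{n>2}n|\Upsilon_\varphi|\Big]\le C\e^{1+c}\|\varphi\| .\label{dense}
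\end{gather}
\end{prop}

\begin{proof}
The first bound follows from \eqref{qb}. Write $\Upsilon=\Upsilon_\varphi$. On $\Omega$ we have $|\Upsilon|\le2|U_\varphi|$, so that
\[
\sup|\bar\Upsilon|\le Ch^{-3/2}\|\varphi\|\le C\e^{-1/2}\|\varphi\| .
\]
We also have $\|n^\circ-1\|_2\le C\e$ and $U_\varphi-\bar\Upsilon=n^\circ(\Upsilon-\bar\Upsilon)+(n^\circ-1)\bar\Upsilon$. Thus \eqref{trans} follows from Lemmas \ref{swap} and \ref{poinc}. So does \eqref{dense}, since by \eqref{crowd}
\[
\int_{n>2}n|\Upsilon|\le C\e\Big(\int n|\Upsilon-\bar\Upsilon|^2\Big)^{1/2}+C\e^2\sup|\bar\Upsilon| .\qedhere
\]
\end{proof}

\section{The collision currents}

Let $\phi\in C^\infty(\T)$ and $\psi\in\cO$. We set
\[
a^+=\frac14\chi_\e(x-x_*)\big(\phi(x)+\phi(x_*)\big),\qquad a^-=\frac1{4\e}\chi_\e(x-x_*)\big(\phi(x)-\phi(x_*)\big),
\]
and we define the currents
\[
I^\pm(\phi\psi)=\frac1{\e^2}\iint a^\pm\,\cA^\pm\psi^R\,\mu(dz)\mu(dz_*).
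\]
We extend $I^\pm$ by linearity to finite sums of products. Symmetrizing the collision term in \eqref{gen}, we find for $\Phi=\phi\psi$
\begin{equation}\label{ito}
g_t(\Phi^R)=g_0(\Phi^R)+\int_0^t\Big[\frac1\e g_s(v\cdot\nabla_x\Phi^R)+\frac1\e I^+(\Phi)+I^-(\Phi)\Big]ds+\mathcal M_t .
\end{equation}
The martingale $\mathcal M$ has jumps $\lesssim(\e N)^{-1}$, which occur at a total rate of at most $CN\e^{-5}\mu(|v|)$. Therefore
\begin{equation}\label{mart}
\E\sup_{t\le T}\mathcal M_t^2\lesssim\e^{-7}N^{-1}\le\e^{20}.
\end{equation}

\subsection{Expansion of the currents}

\begin{prop}\label{cur}
(i) We have $I^\pm(\phi\psi)=O(1)$. If $\psi\in\cN$, then $I^+(\phi\psi)=O(\e^{1+c})$.

(ii) We have
\begin{align}
I^+(\phi\psi)&=\frac1\e g\big(\phi(L\psi)^R\big)+\frac12\int\phi\,\cA^+\psi[q^h,q^h]dx+O(\e^c),\label{Iplus}\\
I^-(\phi\psi)&=-\frac m4\int\Delta\phi\,\av{q^hL^-\psi}dx+O(\e^c).\label{Iminus}
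\end{align}
\end{prop}

\begin{proof}
\emph{Step} 1. We first remove the fast particles and the crowded cubes. Let $\Theta\in[0,1]$ be a fixed smooth function of $(|v|^2+|v_*|^2)/R^2$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Let $\one^\circ$ be the indicator of $\{n(x)\le2,\ n(x_*)\le2\}$. Both are invariant under collisions. If $\Theta<1$, then $\max(|v|,|v_*|)\ge R/2$. By \eqref{crowd} and Lemma \ref{fast},
\begin{equation}\label{act}
\iint w\,\hat\chi_\e(x-x_*)|y|\,\mu(dz)\mu(dz_*)=
\begin{cases}
O(1)&\text{if }w=\Theta,\\
O(\e^{2+c})&\text{if }w=1-\Theta,\\
O(\e)&\text{if }w=\Theta(1-\one^\circ).
\end{cases}
\end{equation}
Let $I_w^\pm$ be the current with the extra factor $w$ in the integrand. It equals $\e^{-2}\Av(\Xi)$ for the antisymmetric family
\[
\Xi=wa^\pm|y|\big[\psi^R(v')\pm\psi^R(v'_*)-\psi^R(v)\mp\psi^R(v_*)\big].
\]
We have $|a^\pm|\le C(1+|x-x_*|/\e)\chi_\e$. Hence $\Xi^2/r\lesssim w\hat\chi_\e|y|$ and $|\Xi|\lesssim\e^{-3}|y|$. By Lemma \ref{flux}-(ii), $I_w^\pm$ is respectively $O(1)$, $O(\e^{1+c})$ and $O(\e^{1/2})$ in the three cases of \eqref{act}.

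Where $\Theta>0$, the four velocities have modulus at most $R$, so that $\cA^\pm\psi^R=\cA^\pm\psi$. Since $\cA^+$ vanishes on $\cN$, this proves (i).

\Step{2} It remains to study $I^\pm_{\Theta\one^\circ}$. Set $k=\Theta\cA^\pm\psi$. The gradient of $a^\pm k$ is $\lesssim\hat\chi_\e/\e$, and $n^\circ\le2$. We may therefore replace the restriction of $\mu$ to $\{n\le2\}$ by $G^\circ M$, with an error $O(\ell\e^{-3})=O(\e)$.

We expand $G^\circ=1+\e g^\circ$. We have $k[1,1]=0$, and $a^\pm k$ is symmetric in $(z,z_*)$. Hence
\begin{equation}\label{exp}
I^\pm=\frac2\e\int\bar a^\pm U_{\psi_1}dx+Q^\pm+O(\e^{1/2}),
\end{equation}
where $\bar a^\pm(x)=\int a^\pm dx_*$, $\psi_1(v)=\int k(v,v_*)M(v_*)dv_*$ and
\[
Q^\pm=\iint a^\pm\,k[g^\circ(x),g^\circ(x_*)]dxdx_* .
\]
The function $\psi_1$ is supported in $\{|v|\le R\}$, has $\av{\psi_1}=0$, and has $C^1$ norm $\lesssim1$. On $\{|v|\le R/2\}$, it differs from $L^\pm\psi$ by at most $C\e^{10}$. Since $\chi$ is even and has a finite moment of some order larger than $2$,
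\begin{equation}\label{abar}
\big|\bar a^+-\tfrac12\phi\big|\le C\e^2,\qquad\big|\bar a^-+\tfrac{m\e}8\Delta\phi\big|\le C\e^{1+c}.
\end{equation}

\Step{3} We treat the linear term in \eqref{exp}. For $I^-$, it equals the right side of \eqref{Iminus}, by \eqref{abar}, \eqref{qb} and \eqref{qh}. For $I^+$, it equals $\e^{-1}\int\phi\,n^\circ\Upsilon_{\psi_1}+O(\e)$. By \eqref{dense}, we may replace $n^\circ$ by $n$ with an error $O(\e^c)$. This gives
\[
\e^{-2}\int\phi\av{G\psi_1}dx=\e^{-2}\mu(\phi\psi_1)+O(\e^2)=\e^{-1}g\big(\phi(L\psi)^R\big)+O(\e).
\]
In the last equality we used Lemma \ref{fast} and $|\av{(L\psi)^R}|\le C\e^{10}$.

\Step{4} We turn to $Q^\pm$. A spherical mean of a smooth function is an average over rotations. So $k=|y|k_0$, where $k_0$ is smooth and supported in $\{|v|,|v_*|\le R\}$, and each derivative of $k_0$ is $\lesssim1$. The Fourier transform of $|y|\zeta(y/2R)$ is $\lesssim(1+|\eta|)^{-4}$. Setting $\varphi_\eta=(e^{i\eta\cdot v})^R$, we obtain a complex measure $\hat k$ such that
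\begin{equation}\label{fourier}
k=\int\varphi_\eta(v)\varphi_{\eta_*}(v_*)\hat k(d\eta,d\eta_*),\qquad\int(1+|\eta|+|\eta_*|)^{1/2}|\hat k|(d\eta,d\eta_*)\lesssim1 .
\end{equation}
Note that $\sup|\varphi_\eta|\le1$ and $\|\varphi_\eta\|\le C(1+|\eta|)^{1/2}$.

We write $g^\circ=\av{g^\circ}+(g^\circ-\av{g^\circ})$. The term quadratic in $\av{g^\circ}$ vanishes, because $k[1,1]=0$. By \eqref{fourier} and symmetry, the remaining terms of $Q^\pm$ are integrals against $\hat k$ of expressions
\[
\iint a^\pm X(x)U_\varphi(x_*)dxdx_* .
\]
Here $\varphi$ is $\varphi_\eta$ or $\varphi_{\eta_*}$, and $X$ is either a bounded multiple of $\av{g^\circ}$ or another function of the form $U_{\varphi_\eta}$. In both cases $\|X\|_2\le C$.

By \eqref{trans}, we may replace $U_\varphi(x_*)$ by $U_\varphi(x)$ with an error $O(\e^c\|\varphi\|)$. In view of \eqref{abar} and \eqref{fourier}, this proves that $Q^-=O(\e^c)$. For $Q^+$, we obtain $\frac12\int\phi XU_\varphi$. Using \eqref{trans} again,
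\[
\int\phi\big(XU_\varphi-X^hU_\varphi^h\big)=\int X\big(\phi U_\varphi-(\phi U^h_\varphi)^h\big)=O(\e^c\|\varphi\|).
\]
Summing the terms back, we get $Q^+=\frac12\int\phi\,k[(g^\circ)^h,(g^\circ)^h]dx+O(\e^c)$. We replace $(g^\circ)^h$ by $q^h$, using \eqref{qh} and $|k|\lesssim1$. We then remove $\Theta$, using \eqref{qb} and the bound $C\e^{10}$ on the norm of $(1-\Theta)\cA^+\psi$ in $L^2(M\otimes M)$. This gives \eqref{Iplus}.
\end{proof}

\subsection{Local equilibrium}
Let $\fg=\rho_h+u_h\cdot v+\theta_h\frac{|v|^2-3}2$ be the orthogonal projection of $q^h$ onto $\cN$. By \eqref{qb}, the fields $\rho_h,u_h,\theta_h$ are bounded by a constant in $L^2(\T)$. Let $P_J$ be the projection onto the frequencies of modulus at most $J$.

\begin{lem}\label{loceq}
Let $\varphi\in L^2(M)$.

(i) If $\av\varphi=0$, then $\lim_{J\to\infty}\limsup_{\e\to0}\bE\|(1-P_J)\av{q^h\varphi}\|_2^2=0$. In particular, this holds for $u_h$ and $\theta_h$.

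(ii) If $\varphi\in\cN^\perp$, then $\bE\|\av{q^h\varphi}\|_2^2\to0$.

(iii) For every $k\in L^2(M\otimes M)$, we have $\bE\|k[q^h,q^h]-k[\fg,\fg]\|_1\to0$.
\end{lem}

\begin{proof}
By \eqref{qb}, it suffices to prove each statement for a dense set of functions.

For (i), take $\varphi=\varphi_0-\av{\varphi_0}$ with $\varphi_0\in C_c^\infty$. By \eqref{qh}, $\|\av{q^h\varphi}-U_{\varphi_0}^h\|_2\le C\e^{1/2}$. Averaging \eqref{trans} over $|e|\le1/J$ gives $\bE\|(1-P_J)U_{\varphi_0}\|_2^2\le C(J^{-2}+\e^c)$.

For (ii), take $\varphi=L\psi$ with $\psi\in C_c^\infty$. Proposition \ref{cur} shows that $g(\phi\varphi^R)=O(\e)$ for every smooth $\phi$. By \eqref{repl}, each Fourier coefficient of $\av{q^h\varphi}$ is $o(1)$. These coefficients are bounded, so (i) gives the claim.

For (iii), take a finite sum of tensor products and apply (ii).
\end{proof}

\subsection{The approximate fluid equations}
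We define three random distributions on $\T$ by
\begin{gather*}
\tilde u_t(\phi)\simeq g_t\big((\phi\cdot v+\e\nabla\phi:\hat\sA)^R\big),\qquad\tilde\rho_t(\beta)\simeq g_t(\beta1^R),\\
\tilde\theta_t(\beta)\simeq\tfrac25g_t\Big(\big(\beta\tfrac{|v|^2-5}2+\e\nabla\beta\cdot\hat\sB\big)^R\Big).
\end{gather*}
Here $\phi$ is a vector field, $\beta$ is a scalar function, and $\simeq$ means that the martingale of \eqref{ito} is subtracted from the right side. These quantities are absolutely continuous in $t$. We also set $\tilde P=\frac53(\tilde\rho+\tilde\theta)$. By \eqref{mart} and \eqref{repl}, for each Fourier coefficient,
\begin{equation}\label{close}
\tilde u=u_h+O(\e^c),\qquad\tilde\theta+\tfrac25\tilde P=\theta_h+O(\e^c),\qquad\tilde\rho=\rho_h+O(\e^c).
\end{equation}

\begin{prop}\label{approx}
For smooth $\phi$ and $\beta$, we have
\begin{align*}
\frac d{dt}\tilde u(\phi)={}&\frac1{3\e}g\big(\dv\phi\,(|v|^2)^R\big)+\int\Big(u_h\otimes u_h-\frac13|u_h|^2I\Big):\nabla\phi\,dx\\
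&+\int u_h\cdot\Big(\nu\Delta\phi+\frac{\nu_0}3\nabla\dv\phi\Big)dx+o(1),\\
\frac d{dt}\tilde\theta(\beta)={}&\int\theta_h\big(u_h\cdot\nabla\beta+\kappa\Delta\beta\big)dx+o(1),\\
\frac d{dt}\tilde\rho(\beta)={}&\frac1\e g(\nabla\beta\cdot v^R)+o(1).
\end{align*}
\end{prop}

\begin{proof}
Let $\Phi_0=\phi\cdot v$ and $\Phi_1=\nabla\phi:\hat\sA$. By \eqref{ito} and Proposition \ref{cur}-(i),
\[
\frac d{dt}\tilde u(\phi)=\frac1\e g(v\cdot\nabla_x\Phi_0^R)+I^+(\Phi_1)+g(v\cdot\nabla_x\Phi_1^R)+I^-(\Phi_0)+O(\e^c).
\]
We have $v\cdot\nabla_x\Phi_0=\nabla\phi:\sA+\frac13|v|^2\dv\phi$. The singular term containing $\sA$ is cancelled by the first term in \eqref{Iplus}, because $L\hat\sA=-\sA$. In the remaining terms, we use \eqref{repl}, \eqref{Iplus} and \eqref{Iminus}, replace $q^h$ by $\fg$ thanks to Lemma \ref{loceq}, and apply Lemma \ref{lin}-(ii).

The second equation is obtained in the same way, with $\Phi_0=\beta(|v|^2-5)/2$ and $\Phi_1=\nabla\beta\cdot\hat\sB$, since then $v\cdot\nabla_x\Phi_0=\nabla\beta\cdot\sB$. For the third, we take $\Phi_0=\beta$ and use $L^-1=0$.
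\end{proof}

\section{Convergence of the particle system}

\subsection{The limit equations}

\begin{prop}\label{limit}
The Fourier coefficients of $(\Pi\tilde u,\tilde\theta)$ are jointly tight in $C([0,T])$. Every limit point $(u,\theta)$ is almost surely bounded and weakly continuous in $L^2$, and solves \eqref{nsf} in the sense of distributions with data $(u_0,\theta_0)$.
\end{prop}

\begin{proof}
\emph{Step} 1. By Proposition \ref{approx}, the derivative of each Fourier coefficient of $(\Pi\tilde u,\tilde\theta)$ is the sum of a term bounded by a constant and a term $o(1)$. The initial values converge in probability to those of $(u_0,\theta_0)$. This follows from \eqref{init} and the bound $\operatorname{Var}g_0(\phi\psi^R)\lesssim(N\e^2)^{-1}$. Tightness follows. By \eqref{close} and \eqref{qb}, any limit point satisfies $\sup_t(\|u_t\|_2+\|\theta_t\|_2)\le C$, and it is thus weakly continuous in $L^2$.

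\Step{2} We fix $J$ and, in this step, apply $P_J$ to all the fields without changing the notation. Write $\tilde u=w+\nabla\Lambda$, where $w=\Pi\tilde u$ and $\Lambda$ has zero mean. Proposition \ref{approx}, \eqref{repl} and \eqref{mart} give
\begin{equation}\label{acou}
\begin{gathered}
\partial_tw=O(1),\qquad\partial_t\tilde\theta=O(1),\\
\e\partial_t\nabla\Lambda+\nabla\tilde P=O(\e),\qquad\e\partial_t\tilde P+\tfrac53\Delta\Lambda=O(\e).
\end{gathered}
\end{equation}
Since the acoustic operator conserves $\frac53\|\nabla\Lambda\|_2^2+\|\tilde P\|_2^2$, the supremum over $[0,T]$ of each of these fields has expectation $\lesssim1$.

Call a field \emph{negligible} if its integral over $[0,t]\times\T$ against any fixed smooth function tends to $0$ in probability, uniformly in $t\le T$. The product of one of our fields with a term $O(\e^c)$ is negligible. So is $\e\partial_t$ of a field or of a product of two fields, by integration by parts.

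By \eqref{acou}, $\nabla\Lambda$ and $\nabla\tilde P$ are of the form $\e\partial_t(\cdots)+O(\e)$. They are therefore negligible, and so are their derivatives and their products with $w$ and $\tilde\theta$. Moreover, up to negligible terms,
\begin{align*}
\dv(\nabla\Lambda\otimes\nabla\Lambda)&=\nabla\Big(\frac12|\nabla\Lambda|^2-\frac3{10}\tilde P^2\Big)-\frac35\e\partial_t(\tilde P\nabla\Lambda),\\
\dv(\tilde P\nabla\Lambda)&=-\e\partial_t\Big(\frac12|\nabla\Lambda|^2+\frac3{10}\tilde P^2\Big).
\end{align*}
These are the identities of \cite{LM1}. Together with \eqref{close}, they show that the following three fields are negligible:
\begin{equation}\label{negl}
\Pi\dv(u_h\otimes u_h-w\otimes w),\qquad\dv(\theta_hu_h-\tilde\theta w),\qquad\Delta(\theta_h-\tilde\theta).
\end{equation}

\Step{3} Let $\phi$ and $\beta$ be trigonometric polynomials, with $\dv\phi=0$, and let $J$ be large. By Lemma \ref{loceq}-(i), we may replace $u_h,\theta_h$ by $P_Ju_h,P_J\theta_h$ in Proposition \ref{approx}. The error is at most $\delta_J+o(1)$ in $\bE$-mean, where $\delta_J\to0$. We then use \eqref{negl} and let $\e\to0$ along a subsequence. We find that
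\[
\sup_{t\le T}\Big|\int(u_t-u_0)\cdot\phi\,dx-\int_0^t\!\!\int\big(P_Ju\otimes P_Ju:\nabla\phi+\nu u\cdot\Delta\phi\big)dxds\Big|
\]
has expectation at most $\delta_J$. The same holds for the temperature equation. Since $u$ and $\theta$ are bounded in $L^2$, we conclude by letting $J\to\infty$.
\end{proof}

\subsection{The energy inequality}

\begin{prop}\label{en}
Every limit point $(u,\theta)$ satisfies \eqref{energy} almost surely.
\end{prop}

\begin{proof}
Fix $t\le T$. Let $\phi_s,\beta_s$ be trigonometric polynomials of fixed degree whose coefficients are $C^1$ in $s$, with $\dv\phi_s=0$. Let $\bar\phi,\bar\beta$ be two more trigonometric polynomials, with $\dv\bar\phi=0$. We set
\[
\Phi_0=\phi\cdot v+\beta\frac{|v|^2-5}2,\qquad\Phi_1=\nabla\phi:\hat\sA+\nabla\beta\cdot\hat\sB,\qquad\bar\Phi=\bar\phi\cdot v+\bar\beta\frac{|v|^2-5}2 .
\]
For a function $\Phi(z)$, let $[\Phi]_{ij}$ be the jump of $\sum_l\Phi(z_l)$ in a collision of $i$ and $j$. We put $\xi=\e[\Psi]$, where $\Psi=\Phi_0^R-\e\Phi_1^R$. This family is antisymmetric, and $|\xi|\lesssim\e$.

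\Step{1} We first derive a pathwise inequality. Let $\E_{\rm eq}$ refer to the process started from $\Gamma$. Its time reversal is the same process with the transport reversed. The exponential martingale of the reversed process, associated with $\xi$, ends at $e^{W}$, where
\[
W=-\sum_{s\le t}\xi(s,\bZ_{s-},\bZ_s)-\frac N{2\e^2}\int_0^t\Av\big(r(e^\xi-1)\big)ds .
\]
Hence $\E_{\rm eq}[e^W\mid\bZ_t]\le1$. Setting
\[
\bar W=N\e\mu_t(\bar\Phi^R)-N\log\int\av{e^{\e\bar\Phi^R}}dx,
\]
we get $\E_{\rm eq}[e^{W+\bar W}]\le1$. The law of our process has density $F_0(\bZ_0)$ with respect to the equilibrium one. Thus $\E[e^{W+\bar W}/F_0(\bZ_0)]\le1$.

On the other hand, for $0<\eta<1$, \eqref{init} and dominated convergence give
\[
\frac1{N\e^2}\log\E[F_0(\bZ_0)^\eta]=\frac1{\e^2}\log\int\av{(1+\e g_0^\e)^{1+\eta}}dx\longrightarrow\eta(1+\eta)\mathcal E_0 .
\]
Here $\mathcal E_0=\frac12\int\av{g_{\rm in}^2}dx$ is the right side of \eqref{energy}. Applying Markov's inequality twice, with $\eta$ small, we obtain for every $\delta>0$
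\begin{equation}\label{path}
\Pr\big(W+\bar W>N\e^2(\mathcal E_0+\delta)\big)\longrightarrow0 .
\end{equation}

\Step{2} In the rest of the proof, $\approx$ means that the difference tends to $0$ in probability. A Taylor expansion, with \eqref{good}, \eqref{repl} and \eqref{mart}, gives
\begin{equation}\label{Wbar}
\frac{\bar W}{N\e^2}\approx\tilde u_t(\bar\phi)+\frac52\tilde\theta_t(\bar\beta)-\frac12\|\bar\phi\|_2^2-\frac54\|\bar\beta\|_2^2+\frac12\Big(\int\bar\beta\Big)^2 .
\end{equation}
The last term is nonnegative and will be dropped.

The sum of the jumps in $W$, divided by $N\e^2$, is the sum of the jumps of $g_s(\Psi)$. As in \eqref{ito} and \eqref{mart}, it is $\approx\int_0^t\cC\,ds$, where
\[
\cC=\frac1{2\e^4}\Av(r\xi)=\frac1\e I^+(\Phi_0)+I^-(\Phi_0)-I^+(\Phi_1)-\e I^-(\Phi_1).
\]
Since $|\xi|\lesssim\e$, and since the last integrand below is $O(1)$ by \eqref{act},
\begin{equation}\label{W}
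\frac W{N\e^2}\approx-2\int_0^t\cC\,ds-\frac14\int_0^t\Av\big(r(\xi/\e^2)^2\big)ds .
\end{equation}

\Step{3} We evaluate the two integrals. The first and last terms of $\cC$ are $O(\e^c)$. Applying \eqref{ito} to $\e\Phi_1$, whose time derivative contributes $O(\e)$, we get
\[
\int_0^tI^+(\Phi_1)ds\approx-\int_0^tg_s(v\cdot\nabla_x\Phi_1^R)ds .
\]
By \eqref{repl}, \eqref{Iminus}, Lemmas \ref{loceq} and \ref{lin}, and \eqref{negl}, it follows that
\begin{equation}\label{C}
\int_0^t\cC\,ds\approx\int_0^t\Big(\nu\,\tilde u_s(\Delta\phi)+\frac52\kappa\,\tilde\theta_s(\Delta\beta)\Big)ds .
\end{equation}

For the second integral, we use the splitting of \eqref{act}. We always have $|\xi|/\e^2\lesssim1/\e$, so the part $1-\Theta$ contributes $O(\e^c)$. Where $\Theta>0$, the conservation laws give
\[
\frac\xi{\e^2}=\frac{\Phi_0(x,v')-\Phi_0(x,v)-\Phi_0(x_*,v')+\Phi_0(x_*,v)}\e-[\Phi_1],
\]
which is $\lesssim1+|x-x_*|/\e$. So the part $\Theta(1-\one^\circ)$ contributes $O(\e)$. In the remaining part, we replace $\mu$ by $G^\circ M$ as in Proposition \ref{cur}, and then $G^\circ$ by $1$, with an error $O(\e)$.

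We now rescale $x-x_*$ by $\e$ and use dominated convergence. The cross term disappears because $\chi$ is even. The limit of $\frac14\Av(r(\xi/\e^2)^2)$ is therefore
\[
-\int\Big(\frac m4\sum_{l=1}^3\av{\partial_{x_l}\Phi_0\,L^-\partial_{x_l}\Phi_0}+\av{\Phi_1L\Phi_1}\Big)dx=\nu\|\nabla\phi\|_2^2+\frac52\kappa\|\nabla\beta\|_2^2 .
\]
The last equality uses Lemma \ref{lin} and $\dv\phi=0$.

\Step{4} We insert these limits, \eqref{Wbar} and \eqref{C} into \eqref{path}. Almost surely, the limit point satisfies
\begin{align*}
&\int\Big(u_t\cdot\bar\phi-\frac12|\bar\phi|^2\Big)dx+\frac52\int\Big(\theta_t\bar\beta-\frac12\bar\beta^2\Big)dx\\
&\quad-\int_0^t\!\!\int\Big(\nu\big(2u\cdot\Delta\phi+|\nabla\phi|^2\big)+\frac52\kappa\big(2\theta\Delta\beta+|\nabla\beta|^2\big)\Big)dxds\le\mathcal E_0 .
\end{align*}
Taking the supremum over a countable dense set of test functions gives $(u,\theta)\in L^2(0,t;H^1)$ and \eqref{energy} at time $t$. This holds almost surely for all rational $t$ and for $t=T$, hence for all $t$ by weak lower semicontinuity.
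\end{proof}

\subsection{Proof of Theorem \ref{main}}
It remains to remove the truncation. The entropy inequality and \eqref{L2} give, for every $t$,
\[
\E\Big[\mu_t\Big(\frac{|v|^2}4\one_{|v|\ge R}\Big)\Big]\le C_0\e^2+\log\Big\langle\exp\Big(\frac{|v|^2}4\one_{|v|\ge R}\Big)\Big\rangle\le C\e^2 .
\]
With \eqref{repl} and \eqref{mart}, this shows that the Fourier coefficients of $u^\e-\tilde u$, of $\theta^\e-\tilde\theta$ and of $\frac13\int|v|^2g_t(dx,dv)-\tilde P$ are $O(\e)$. Point (i) now follows from Propositions \ref{limit} and \ref{en}.

For the nonzero frequencies, point (ii) holds because $\nabla\Lambda$ and $\nabla\tilde P$ are negligible. At the zero frequency, $u^\e-\Pi u^\e$ vanishes. The quantity $g_t(|v|^2)$ is conserved, and it converges in probability to $\int\av{g_{\rm in}|v|^2}dx=0$. \qed

\subsection{Proof of Corollary \ref{cor}}
For fixed $\lambda\in(0,1]$, the kernel $\lambda^{-3}\chi(\cdot/\lambda)$ satisfies \eqref{chi} with other constants, and $m$ is replaced by $\lambda^2m$. So Theorem \ref{main} applies with coefficients $(\nu_\lambda,\kappa_\lambda)$, which tend to $(\nu_0,\kappa_0)$ as $\lambda\to0$. By \eqref{energy} and the Aubin--Lions lemma, any sequence of elements of $\cS(\nu_\lambda,\kappa_\lambda)$ with $\lambda\to0$ has a subsequence converging for $d$ to an element of $\cS(\nu_0,\kappa_0)$. Hence
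\[
\sup\big\{d\big(U,\cS(\nu_0,\kappa_0)\big):U\in\cS(\nu_\lambda,\kappa_\lambda)\big\}\longrightarrow0\qquad\text{as }\lambda\to0 .
\]
A diagonal argument provides $\lambda_\e$. \qed

\end{document}
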